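\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cv}{\operatorname{covol}}

\title{A unit theorem for the Gersten complex of an arithmetic scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\X$ be a connected regular scheme of any dimension, projective and flat over $\Z$, with field of constants $k$. We show that the first homology group $CH_0(\X,1)$ of the Gersten complex of Milnor $K$-theory is, up to torsion, the unit group of $k$. It follows that this group has finite rank for every flat separated scheme of finite type over $\Z$. In dimension two, the proof also shows that Bloch's group $V$ of a curve over a number field is torsion, and that the regulator on its integral $K_2$ spans Deligne cohomology.
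\end{abstract}

\section{Introduction}

Let $\X$ be a separated scheme of finite type over $\Z$. We write $\X_{(i)}$ for its set of points of dimension $i$, and $M_\Q$ for $M\otimes\Q$. Kato \cite{Ka} defined a complex
\begin{equation}\label{cx}
\cdots\to\bigoplus_{x\in\X_{(2)}}K_2^M(\kappa(x))\xrightarrow{\ \partial\ }\bigoplus_{x\in\X_{(1)}}\kappa(x)^*\xrightarrow{\dv}\bigoplus_{x\in\X_{(0)}}\Z .
\end{equation}
We denote its homology groups by $A_i(\X)$. For a smooth variety of dimension $n$ over a field, the analogous complex modulo $l$ computes the row $q=n$ of the Bloch--Ogus spectral sequence. Pirutka \cite{Pi} found birational invariants in that row, over separably closed fields and over finite fields. Over a finite field the row above it is determined by a theorem of Kerz and Saito \cite{KeS}. Here we consider the complex (\ref{cx}) itself, whose rank cannot be seen with finite coefficients.

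Suppose that $\X$ is connected, regular, projective and flat over $\Z$, and write $H^0(\X,\mathcal O)=O_k$. For $\X=\operatorname{Spec}O_k$, the groups $A_0$ and $A_1$ are the class group and the unit group. In every dimension $A_0(\X)=CH_0(\X)$ is finite, by Bloch \cite{Bl} and Kato--Saito \cite{KS}. We prove the corresponding extension of Dirichlet's theorem to $A_1(\X)=CH_0(\X,1)$. The norm is an isomorphism
$$A_1(\X)_\Q\xrightarrow{\ \sim\ }(O_k^*)_\Q$$
(Theorem \ref{main}).

The essential case is that of a regular model of a curve $Y/k$ (Theorem \ref{curves}). There the statement contains Bloch's conjecture that $V(Y)=\ker[SK_1(Y)\to k^*]$ is torsion (\cite{Bl}, cf.\ \cite{Ra}). It also contains the rational surjectivity of the boundary map from $K_2(Y)$ to the bad fibres, expected since the computations of Bloch and Grayson \cite{BG}. The same proof gives the lower bound in Beilinson's conjecture on the rank of the integral part of $K_2(Y)$. Earlier constructions of such elements use special curves, for instance modular curves \cite{Be} or the families of \cite{DJZ} and \cite{LJ}.

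Section \ref{rem} contains reminders. In Section \ref{app} we reduce everything to a statement about real-valued reciprocity laws on a curve over $\Q$. It is proved in Section \ref{an}. We use pairs of horizontal curves that meet only at points of small norm, as in index calculus. They give many more equations than unknowns, and a variance computation determines the solutions. This use of a spectral gap is in the spirit of Garland \cite{Ga}. Averaging over coefficients to control the values of a polynomial is in the spirit of Skorobogatov and Sofos \cite{SS}.

All results hold up to torsion. We do not prove that $A_1(\X)$ is finitely generated, nor that the regulator is injective. We also leave open the finiteness of the invariants of \cite{Pi} over a finite field.

\section{Reminders on the complex}\label{rem}

An \emph{arithmetic surface} is a connected regular scheme of dimension two, projective and flat over $\Z$. By Lipman's resolution, every smooth projective curve over a number field has such a model.

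\begin{enumerate}
\item \textbf{Functoriality} \cite{Ka}. The complex (\ref{cx}) is covariant for proper maps. This gives the norm $A_1(\X)\to O_k^*$. A closed subscheme and its complement give a long exact localization sequence. For an arithmetic surface $\Y$ with generic fibre $Y$, one obtains
\begin{equation}\label{loc}
H^0(Y,\mathcal K_2)\to\bigoplus_vA_1(\Y_v)\to A_1(\Y)\to SK_1(Y)\to\bigoplus_vA_0(\Y_v).
\end{equation}

\item \textbf{Unit classes.} A closed point $P$ of the generic fibre and a unit of the ring of integers of $\kappa(P)$ define a cycle of degree one in (\ref{cx}). A sum of such cycles is called a \emph{unit class}.

\item \textbf{Finiteness.} A scheme finite over $\Z$ has finite Picard group. On a connected projective curve over a finite field, zero-cycles of degree zero are torsion in $A_0$. The group $A_0$ of any scheme of finite type over $\Z$ is finitely generated \cite{KS}.

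\item \textbf{The regulator} (cf.\ \cite{DJZ}). Let $Y(\C)$ be the set of complex points of $Y$ as a $\Q$-scheme. Let $\sigma$ be a $1$-cycle on $Y(\C)$ with $\bar\sigma=-\sigma$ that avoids the algebraic points. The formula
$$r_\sigma\{f,h\}=\int_\sigma\log|f|\,d\arg h-\log|h|\,d\arg f$$
defines a homomorphism $K_2(k(Y))\to\R$. On $A_2(\Y)$ it depends only on the homology class of $\sigma$. This gives the regulator $A_2(\Y)\to H^1(Y(\C),\R)^-$, which commutes with pullback and norm along finite maps. The group $A_2(\Y)_\Q$ is the integral part of $K_2(Y)_\Q$.

\item \textbf{Real characters.} Let $K$ be a totally imaginary number field. By Dirichlet's theorem, every homomorphism $\chi:K^*\to\R$ can be written uniquely as
\begin{equation}\label{dir}
\chi(x)=\sum_{\mathfrak p}a_{\mathfrak p}v_{\mathfrak p}(x)+\sum_{v\mid\infty}\alpha_v\log|x_v|^2,\qquad\sum_v\alpha_v=0 .
\end{equation}
It kills the units if and only if $\alpha=0$.
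\end{enumerate}

\section{Computation of the invariant}\label{app}

\subsection{Reduction to units}

The following moving lemma is of a known type, cf.\ \cite{GLL}.

\begin{lem}\label{move}
Let $\Delta$ be a divisor on an arithmetic surface, and let $Z$ be a closed subscheme finite over $\Z$. There are $N\ge1$ and a function $h$ such that $\dv h=N\Delta+R$, with $R$ horizontal and disjoint from $Z$.
\end{lem}

\begin{proof}
Enlarge $Z$ so that it meets every vertical curve. Choose $N$ with $\mathcal O(N\Delta)|_Z$ trivial. Choose a sufficiently ample $\mathcal H$ that is trivial on $Z$. Lift generators on $Z$ to sections of $\mathcal H(-N\Delta)$ and of $\mathcal H$, and take their quotient.
\end{proof}

\begin{prop}\label{units}
For an arithmetic surface $\Y$, the unit classes span $A_1(\Y)_\Q$.
\end{prop}

\begin{proof}
Let $\chi=(\chi_C:\kappa(C)^*\to\R)_{C\in\Y_{(1)}}$ kill boundaries and unit classes. It suffices to show that $\chi$ factors through $\dv$. We extend $\chi$ by zero to the exceptional curves of point blow-ups.

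For $C$ horizontal, write $\chi_C=\sum_b\gamma(b)\deg(b)v_b$. Here $b$ runs through the branches of $C$, that is, the finite places of $\kappa(C)$, and degrees are taken over the prime field.

Let $E$ be the exceptional curve of the blow-up at a closed point $x$. Let $f$ have horizontal divisor on $\Y$, with $v_E(f)=0$. Lemma \ref{move} gives $h$ with $\dv h=NE+R$ and $R$ disjoint from $\dv f$. Then $f$ is a unit along $R$, and $\chi(\partial\{f,h\})=0$ reads
$$\sum_Cv_C(f)\sum_{b\text{ of }C}\deg(b)v_b(E)\gamma(b)=0 .$$
By Lemma \ref{move}, every horizontal divisor of multiplicity zero at $x$ has a multiple that agrees near $x$ with such a $\dv f$. Consider the mean of $\gamma$ over the branches of $C$ at $x$, with weights $\deg(b)v_b(E)$. It follows that this mean is a number $\phi(x)$ independent of $C$. The same holds on every blow-up of $\Y$.

Let $x'\in E$ be a closed point. Choose a horizontal curve whose tangent cone at $x$ is the irreducible form defining $x'$. It has a single branch at $x$, and this branch passes through $x'$. So $\phi(x')=\phi(x)$. Blowing up until a given $C$ is regular, we get $\gamma(b)=\phi(x)$ for every branch $b$ at $x$. After subtracting $(\phi\cdot\deg)\circ\dv$, we may assume that $\chi_C=0$ for all horizontal $C$.

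Now let $C$ be vertical and $\bar f\in\kappa(C)^*$. Choose a horizontal divisor $H$ that meets all vertical curves, such that $\bar f$ is invertible along $C\cap H$. A power $\bar f^N$ equals $1$ on $C\cap H$, so it extends by $1$ to $C\cup H$. Write this extension as a quotient of two sections of a sufficiently ample bundle, both invertible on $H$, and lift them to $\Y$. We get $f$ with horizontal divisor and $f|_C=\bar f^N$. Take $h$ with $\dv h=N'C+(\text{horizontal})$. The symbol $\{f,h\}$ gives $\chi_C(\bar f)=0$.
\end{proof}

\subsection{Arithmetic surfaces}

The next statement is proved in Section \ref{an}.

\begin{theo}\label{key}
Let $\X$ be an arithmetic surface whose generic fibre $X$ is geometrically connected over $\Q$, with $X(\R)=\emptyset$. Let $\sigma$ be as in Section \ref{rem}. Let $c\in\R$, with $c=0$ if $\sigma$ is homologous to zero. Suppose that homomorphisms $\chi_C:\kappa(C)^*\to\R$ satisfy
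\begin{equation}\label{rec}
\sum_{C\in\X_{(1)}}\chi_C(\partial_C\xi)=c\,r_\sigma(\xi)\qquad\text{for all }\xi\in K_2(\Q(X)).
\end{equation}
Then $c=0$, and $\chi$ kills all unit classes.
\end{theo}

\begin{theo}\label{curves}
Let $\Y$ be an arithmetic surface whose generic fibre $Y$ has genus $g$ and field of constants $k$.
\begin{itemize}
\item[(i)] The norm $A_1(\Y)_\Q\to(O_k^*)_\Q$ is an isomorphism.
\item[(ii)] The group $V(Y)$ and the cokernel of $H^0(Y,\mathcal K_2)\to\bigoplus_vA_1(\Y_v)$ are torsion.
\item[(iii)] The regulator $A_2(\Y)\otimes\R\to H^1(Y(\C),\R)^-$ is surjective. In particular $\dim A_2(\Y)_\Q\ge g[k:\Q]$.
\end{itemize}
\end{theo}

\begin{proof}
We work with rational coefficients. First let $\X$ be as in Theorem \ref{key}. The case $c=0$ shows that every unit class is a boundary. If $r_\sigma$ vanishes on $A_2(\X)=\ker\partial$, it factors through $\partial$. Then (\ref{rec}) has a solution with $c=1$, so $\sigma$ is homologous to zero. This proves (iii) for $\X$.

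For general $Y$, let $L\supset k$ be finite and Galois over $\Q$. Let $X$ be a general ample complete intersection curve in the product of $\operatorname{Res}_{L/\Q}Y_L$ with a conic without real points. There is a finite map $\varphi:X_L\to Y_L$, and $J(X)\to\operatorname{Res}_{L/\Q}J(Y_L)$ is surjective.

Call an element of $K_2$ of a function field \emph{horizontal} if its residue along every vertical curve of every regular model is torsion. This property is stable under restriction and norm. It holds when the boundary on one regular model is a unit class, because a residue on an exceptional curve then has zero divisor.

So the correspondence $X\leftarrow X_L\to Y$ maps $A_2(\X)_\Q$ to $A_2(\Y)_\Q$. It is surjective on $H^1$, which gives (iii).

In (i), surjectivity is clear. By Proposition \ref{units}, we must show that a unit class of norm one is a boundary. For $L$ large, it is the pushforward of a sum of classes $a\otimes u$, where $a$ is a divisor of degree zero on $Y_L$ and $u\in O_L^*$. Choose a $\Q$-divisor $a'$ of degree zero on $X_L$ with
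$$\varphi_*a'\sim a,\qquad \varphi_*(\tau a')\sim0\quad\text{for }1\ne\tau\in\operatorname{Gal}(L/\Q).$$
The pushforward of $a'\otimes u$ to $X$ is the boundary of a horizontal element. Restrict this element to $X_L$ and take its norm to $Y_L$. The result has boundary $\sum_\tau\varphi_*(\tau a')\otimes\tau u$. After correcting by symbols $\{f,\tau u\}$, which are horizontal, the boundary is $a\otimes u$. Taking the norm to $Y$ proves (i).

An element of $V(Y)$ has degree zero on each fibre, so a multiple of it lifts to $A_1(\Y)$. Thus (ii) follows from (i) and (\ref{loc}).
\end{proof}

\subsection{Arbitrary dimension}

\begin{theo}\label{main}
Let $\X$ be a connected regular scheme, projective and flat over $\Z$, with $H^0(\X,\mathcal O)=O_k$. The norm $A_1(\X)_\Q\to(O_k^*)_\Q$ is an isomorphism.
\end{theo}

\begin{proof}
We may assume $\dim\X\ge2$. Surjectivity is clear. We first show that unit classes span.

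Let $\xi=\sum(C_i,f_i)$ be a cycle. Let $\Sigma\subset\X$ be a finite set of closed points that meets each $C_i$ and contains the images of all zeros and poles of the $f_i$ on the normalizations $\tilde C_i$. Add to $\xi$ a horizontal curve through each point of $\Sigma$, with the function $1$.

Embed $\coprod\tilde C_i$ in some $\mathbb P^N_\X$, with $N\ge2$. For $x\in\Sigma$, choose a smooth connected curve $D_x\subset\mathbb P^N_{\kappa(x)}$ through all points of $\coprod\tilde C_i$ above $x$ (Bertini, \cite{Po}). Call these points marked. The part of $\sum\dv f_i$ above $x$ has degree zero, so it is torsion in $\operatorname{Pic}D_x$. Hence a multiple of $\xi$ lifts to a cycle on $Z=\bigcup\tilde C_i\cup\bigcup D_x$ whose functions have zeros and poles only at marked points.

At a marked point, $Z$ is a union of two regular curves, so it has embedding dimension at most two. By Serre vanishing, there is a subscheme containing $Z$ that is regular of dimension two at every marked point. Its irreducible component through a marked point above $x$ contains $D_x$ and every $\tilde C_i$ meeting $D_x$. So this component is flat over $\Z$. Resolve these components without changing them near the marked points. We see that a multiple of $\xi$ comes from the groups $A_1$ of arithmetic surfaces. By Proposition \ref{units}, unit classes span $A_1(\X)_\Q$.

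Finally, take a unit class of norm one. Its points lie on a smooth geometrically connected curve in the generic fibre, by Bertini's theorem. This curve has a regular model mapping to $\X$, and Theorem \ref{curves}(i) applies.
\end{proof}

\begin{cor}
If $\X$ is flat, separated and of finite type over $\Z$, then $A_1(\X)$ has finite rank.
\end{cor}

\begin{proof}
By localization and the finite generation of $A_0$, we may assume that $\X$ is proper. By de Jong's theorem there is a proper surjection $\X'\to\X$ with $\X'$ regular, projective and flat over $\Z$. The induced map of complexes is rationally surjective in degrees at most one. In degree zero its kernel is spanned by the images of zero-cycles of $\X'\times_\X\X'$ under the difference of the projections. So the cokernel of $A_1(\X')_\Q\to A_1(\X)_\Q$ is a subquotient of $A_0(\X'\times_\X\X')_\Q$.
\end{proof}

\section{Reciprocity laws with real values}\label{an}

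We keep the hypotheses of Theorem \ref{key}, and fix a closed point $P_0\in X$ and a unit $\varepsilon$ of $\kappa(P_0)$. From now on $k$ denotes an integer.

\subsection{Two families of curves}

Choose $\pi=T_1/T_0:X\to\mathbb P^1_\Q$ of degree $n\ge4$ such that:
\begin{itemize}
\item every geometric fibre has at least $n-1$ points, so that the monodromy group is $S_n$;
\item $\pi$ is injective on $P_0(\C)$;
\item $\pi$ is nonconstant on every vertical curve of $\X$.
\end{itemize}
For this, take a general pair of sections of a sufficiently ample bundle on $\X$. Congruence conditions on the pair give the last property on the singular fibres. Saturating the lattice spanned by the pair gives it on the smooth fibres.

Let $\X'$ be the normalization of $\mathbb P^1_\Z$ in $\Q(X)$. It is finite and flat over $\mathbb P^1_\Z$, and every vertical curve of $\X$ appears on it. Put $R_b=H^0(\X',\pi^*\mathcal O(b))$. For a primitive $t\in\Z^2$, let $C_t=\operatorname{Spec}O_t$ be the fibre of $\pi$ over $t$, and put $K_t=O_t\otimes\Q$. A section $d\in R_b$ has a value $d(t)\in O_t$. We write $D$ for its zero scheme.

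Choose sections $z',z''$ of the same large degree, with $z'(P_0)=0$. We require that $z=z'z''$ have simple zeros on $X(\C)$, with distinct images under $\pi$, and that it vanish on no vertical curve. General primitive sections with suitable congruence conditions will do.

Then $Z=\{z=0\}$ is the spectrum of an order in a product of number fields. So for a suitable large $b$ there are $d_1,d_2\in R_b$, invertible on $Z$, such that $d_1/d_2$ is a positive power of $\varepsilon$ at $P_0$ and is $1$ at the other generic points of $Z$. Put $d_0=0$, $z_0=1$ and $z_1=z_2=z$. Put $\Lambda_j=R_{b-\deg z_j}$ for $j=0,1,2$.

\medskip\noindent\emph{Real parameters.} Let $U_j\subset R_b\otimes\R$ be $z_j$ times a small general closed ball in $\Lambda_j\otimes\R$. Let $U=U_0\sqcup U_1\sqcup U_2$. Each $\delta$ near $U$ has simple zeros $Q_w,\bar Q_w$. They lie off $\sigma$ and have distinct images under $\pi$, so these images are not real.

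Let $I$ be a small closed square of points $\gamma=(\gamma_0,\gamma_1)$ with $\gamma_0>0$. We choose it so that $\tau=\gamma_1/\gamma_0$ avoids $0$, the branch values of $\pi$, and $\pi(\sigma)$. Let $P_v(\tau),\bar P_v(\tau)$ be the points above $\tau$, so that $\delta(\gamma)\in\C^{n/2}$. Put
$$\ell_v=\log|\delta(\gamma)_v|^2,\qquad\ell'_w=\log|\gamma_1-\gamma_0\pi(Q_w)|^2,\qquad s=\sum_v\ell_v,$$
$$r(\gamma,\delta)=r_\sigma\{\gamma_1-\gamma_0\pi,\ \delta/T_1^b\}.$$
The difference $s-\sum_w\ell'_w$ depends only on $\delta$. For fixed $\gamma$, the functions $1,\ell_v$ are linearly independent on $U_0$. For fixed $\delta$, the functions $1,\ell'_w$ are linearly independent on $I$.

\medskip\noindent\emph{Integral parameters.} Let $W=w_0!$ with $w_0$ large, and let $B\to\infty$. Put
$$B'=B^{C_0},\qquad V=B'B^b,\qquad y=V^{n/k},\qquad Q=(\log B)^{2(n+k)+1}.$$
The constant $C_0$ is large. The integer $k$ is then chosen so large that $y\le B^{1/100}$ and that $|s|\le k-10$ near $I\times U$.

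Choose $t$ uniformly among the points of $\Z^2\cap BI$ with $t\equiv(1,0)\bmod W$. Modify $d_j$ modulo $z_j\Lambda_j$ so that $d_j(1,0)$ is a unit modulo $W$. Choose $j$ uniformly, and put $d=d_j+z_je$, where $e\in\Lambda_j$ and $e(1,0)\equiv0\bmod W$. The weight of $e$ is a smooth function of $e/B'$, positive exactly on the interior of the chosen ball. Put $\gamma=t/B$ and $\delta=d/B'$. For primitive $t$, the value $d(t)$ lies in a fixed invertible class modulo $\mathfrak f_t=Wz_j(t)O_t$.

Let $\mathcal P$ be the set of points $x\in\X'(\mathbb F_p)$ such that $u(x)=\log(p/y)\in[-1,1]$ and the fibre of $\pi$ through $x$ is \'etale and disjoint from $Z$. By Weil's bound there are $p+O(\sqrt p)$ of them above $p$. Put $\theta(p)=\log p/2p$. The sum of $\theta(p)$ over these primes tends to $1$.

For numbers $c_p=O(\theta(p))$ with sum $\Sigma$, and for fixed $i\ge2$, Newton's identities give
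\begin{equation}\label{newton}
\sum_{p_1,\dots,p_i\text{ distinct}}c_{p_1}\cdots c_{p_i}=\Sigma^i+O\big(y^{-2/3}\max(|\Sigma|,y^{-1/3})^{i-2}\big).
\end{equation}

\subsection{Hecke characters of the fibres}

A Hecke character of $K_t$ is a \emph{norm character} if it factors through the norm to $\Q$. The next lemma uses the Hal\'asz--Montgomery method, in the manner of Duke and Kowalski \cite{DK}.

\begin{lem}\label{good}
For every $A$ there is $\epsilon_0\in(0,1/16)$, independent of $C_0$ and $k$, with the following property. For all but $o(B^2)$ primitive $t$, the algebra $K_t$ is a field and:
\begin{itemize}
\item[(a)] every unitary Hecke character $\psi$ of analytic conductor at most $B^A$ that is not a norm character satisfies $|\sum_{x\in\mathcal P\cap C_t}\theta(p)\psi(x)|\le y^{-\epsilon_0}$;
\item[(b)] for every primitive Dirichlet character $\omega$ of conductor at most $Q^3$ and every real $|\xi|\le Q^3$,
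$$\sum_{x\in\mathcal P\cap C_t}\theta(p)\omega(p)e^{i\xi u(x)}=1_{\omega=1}\frac{\sin\xi}{\xi}+O(Q^{-10}).$$
\end{itemize}
\end{lem}

\begin{proof}
The sum in (b) has mean $\sum_p\theta(p)\omega(p)e^{i\xi u}+O(y^{-1/2})$ and variance $O(\log y/y)$. So (b) follows from the Siegel--Walfisz theorem and from Chebyshev's inequality, applied on a $Q^{-11}$-net of values of $\xi$.

By the quantitative Hilbert irreducibility theorem (\cite{Se}, \S13), $K_t$ is a field for almost all $t$. By the same theorem, all but $O(B^{7/2}\log B)$ pairs $(t,t')$ give fields $K,K'$ with joint Galois group $S_n\times S_n$. Call such a pair independent.

For an independent pair, we claim that if $\psi$ and $\psi'$ induce the same character of $KK'$, then $\psi$ is a norm character. Let $H,H'$ be the Weil groups of $K,K'$, and let $N,N'$ be those of their Galois closures. The Weil group of $\Q$ is $NN'$. The common restriction of $\psi$ and $\psi'$ to $N\cap N'$ is invariant under $H$ and $H'$, hence under $NN'$. So $\psi([x,x'])$ is bimultiplicative on $N\times N'$. It is trivial for $x'\in N'\cap H$. As $S_{n-1}$ normally generates $S_n$, it is trivial for all $x'$. Thus $xx'\mapsto\psi(x)\psi'(x')$ is a character of $NN'$ extending $\psi$. This proves the claim.

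Suppose that (a) fails for a positive proportion of $t$. By Tur\'an's theorem it fails for $J\ge B^{1/3}$ pairwise independent values, with characters $\psi_1,\dots,\psi_J$. Let $a_h(m)$ be the Dirichlet coefficients of $L(\cdot,\psi_h)$.

For $h\ne h'$, consider the Dirichlet series with coefficients $\mu^2(m)a_h(m)\overline{a_{h'}(m)}$. It is a Hecke $L$-function of the compositum, times an Euler product that is $B^{O(1)}$ in real part at least $3/4$. By the claim, applied after a twist, this $L$-function is entire. The convexity bound gives
$$\sum_m\mu^2(m)a_h(m)\overline{a_{h'}(m)}e^{-m/M}\ll B^CM^{3/4},$$
where $C$ depends only on $\pi$ and $A$. For $h=h'$ the sum is at most $M^{1+o(1)}$.

Choose $i$ with $M=y^i\in[B^{8C},B^{8C+1}]$. By (\ref{newton}), we have $|\sum_m\beta(m)a_h(m)|\gg M^{-\epsilon_0}$ for every $h$. Here $\beta(p_1\cdots p_i)=i!\,\theta(p_1)\cdots\theta(p_i)$ is supported on squarefree integers of size $M$, and $\sum\beta(m)^2\le M^{-1+o(1)}$. By Cauchy--Schwarz,
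$$J^2M^{-2\epsilon_0}\le M^{-1+o(1)}\,(JM+J^2M^{7/8}).$$
So $J\le M^{2\epsilon_0+o(1)}$. This is a contradiction if $\epsilon_0$ is small in terms of $C$.
\end{proof}

We fix a large $A$, independent of $C_0$ and $k$, and call the values of $t$ in the lemma \emph{good}.

\subsection{Intersections at points of small norm}

For an ideal $\mathfrak m$ of $O_t$, let $\kappa(\mathfrak m)$ be the residue at $1$ of the Euler product over the maximal ideals of $O_t$ that do not contain $\mathfrak m$. Put $\kappa_t=\kappa(\mathfrak f_t)$. The classical upper bound for the residue of $\zeta_{K_t}$ gives $\kappa_t\ll(\log B)^n$.

We define two measures, by their densities with respect to the law of $(t,d)$. In both, the $x_i$ are points of $\mathcal P$ above distinct primes $p_i$.
\begin{itemize}
\item $\PP_0$ gives weight $\frac14\log p_1\log p_2$ to $(t,d,x_1,x_2)$ when $x_1,x_2\in C_t\cap D$.
\item $\PP$ gives weight $\kappa_t\prod_{i=1}^k\frac12\log p_i$ to $(t,d,x_1,\dots,x_k)$ when $t$ is good and $d(t)O_t=x_1\cdots x_k$.
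\end{itemize}
The mass of $\PP_0$ tends to $1$. We normalize it, and write $\E_0$ for its expectation. Put $u_i=u(x_i)$. Let $f_i$ be the density of a sum of $i$ independent uniform variables on $[-1,1]$. The function
$$\Psi=f_{k-2}(s(\gamma,\delta)-u_1-u_2)$$
is continuous, and is bounded above and below by positive constants.

\begin{prop}\label{mix}
Let $B\to\infty$, and let $w_0\to\infty$ slowly enough. The following hold up to $o(1)$, uniformly for functions $f,f',h$ bounded by $1$.
\begin{itemize}
\item[(I)] $\E_0[f(t,x_1)f'(t,x_2)h(d,x_2)]=\E_0[\E_0(f\mid t)\,f'h]$, and likewise with $t$ and $d$ exchanged.
\item[(II)] $\E_0[f(t,x_1)h(d,x_1)]=\E_0[\E_0(f\mid x_1)\,\E_0(h\mid x_1)]$.
\item[(III)] $\E_0[f(t,x_1)h(d,x_2)]=\E_0f\cdot\E_0h$.
\item[(IV)] $\int f(t,x_1,x_2)h(d,x_1,x_2)\,d\PP=\E_0[\Psi fh]$.
\end{itemize}
Under $\PP_0$, the laws of $\gamma$ and $\delta$ converge to measures with supports $I$ and $U$, and $u_1$ becomes uniform on $[-1,1]$.
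\end{prop}

\begin{proof}
The variables $t$ and $d$ are equidistributed modulo any product of four of our primes, with negligible error. So the events $x\in C_t$ have probability $1/p$. They are pairwise independent, except within a fibre of $\pi$. The same holds for the events $x\in D$, and also after conditioning at a different prime.

Hence the sums of $\theta(p)$ over $\mathcal P\cap C_t$ and over $\mathcal P\cap D$ tend to $1$ in $L^2$. Thus, up to $o(1)$, the variables $t$ and $d$ each keep their law under $\PP_0$. Also $x_1$ and $x_2$ are independent, both unconditionally and given either $t$ or $d$. Given $(x_1,x_2)$, the variables $t$ and $d$ are independent. By Bessel's inequality, a bounded function $f$ of $(t,x_1)$ or of $(d,x_1)$ satisfies
$$\E_0\big|\E_0(f\mid x_1,x_2)-\E_0(f\mid x_1)\big|^2=o(1).$$
These facts give (I), (II), (III) and the last assertion.

For (IV), we fix $w_0$ and prove it with error $O(w_0^{-1/2})+o(1)$. Fix $j$, $x_1$ and $x_2$. From now on, $t$ and $d$ are conditioned to pass through $x_1$ and $x_2$.

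Let $t$ be good. Let $\mathcal A$ be the set of $v\in d_j(t)+\mathfrak f_t$ that lie in the ideal $x_1x_2$. For $v\in\mathcal A$, put
$$F_t(v)=\rho(v/V)\Big(\kappa_t\sum_{vO_t=x_1\cdots x_k}\ \prod_{i\ge3}\tfrac12\log p_i-f_{k-2}\big(\log N(v/V)-u_1-u_2\big)\Big).$$
Here $\rho\in C_c^\infty((\C^*)^{n/2})$ equals $1$ at all values $\delta(\gamma)$. Put $F_t=0$ if $t$ is not good. Such $t$ have $\PP_0$-probability $O(1/w_0)+o(1)$. By Cauchy--Schwarz, it suffices to prove
\begin{equation}\label{goal}
\E_{t,t'}\big|\E_d\,F_t(d(t))F_{t'}(d(t'))\big|\ll1/w_0+o(1).
\end{equation}

We use the norm $\|F\|^2=V^{-n}\cv(x_1x_2\mathfrak f_t)\sum_{\mathcal A}|F|^2$. Both $\|F_t\|^2$ and $\sup|F_t|^2$ are $o(Q)$. Let $\varphi\ge0$ be a Schwartz function on $\C^{n/2}$ of integral one, whose Fourier transform has compact support. Let $\varphi_H$ be its normalized dilate by $H=V/Q^2$. With $\mathfrak g=p_1p_2\mathfrak f_t$, put
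$$G_{t,q}(v)=\cv(q\mathfrak g)\sum_{h\in q\mathfrak g}F_t(v+h)\varphi_H(h),\qquad1\le q\le B^2 .$$
Since $C_0$ is large, Poisson summation shows that the weights sum to $1$.

Expand the condition $h\in q\mathfrak g$ in characters of $\mathfrak g$. This gives $G_{t,q}=\sum_{q'\mid q}G^*_{t,q'}$, where $G^*_{t,q'}$ collects the characters of order $q'$. Different characters contribute functions with disjoint Fourier supports. So the $G^*_{t,q}$ are orthogonal, and
\begin{equation}\label{pars}
\sum_{q\le B^2}\|G^*_{t,q}\|^2\le\|F_t\|^2=o(Q).
\end{equation}

\emph{Step 1: small moduli.} Let $q\le Q$ and $\mathfrak m=q\mathfrak g(x_1x_2)^{-1}$. Put
$$\mathfrak S_q(v)=\prod_{\mathfrak p\supset\mathfrak m,\ \mathfrak p\not\supset\mathfrak f_t}\frac{1_{v\notin\mathfrak p}}{1-1/N\mathfrak p}.$$
Let $M(v)$ be the continuous average of $\rho f_{k-2}$ against $\varphi_H(\,\cdot-v)$. We claim that
\begin{equation}\label{small}
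G_{t,q}(v)=M(v)(\mathfrak S_q(v)-1)+O_W\big(Q^{-4}(1+|v|/V)^{-n}\big).
\end{equation}
The second term of $F_t$ contributes $-M(v)$ as a Riemann sum. The first term contributes zero if $\mathfrak S_q(v)=0$. So assume that $\mathfrak S_q(v)\ne0$.

Let $\mathcal U$ be the group of units of $\hat O_t$ that are congruent to $1$ modulo $\mathfrak m$. The generators of $x_1\cdots x_k$ in $v+q\mathfrak g$ form the set $K_t^*\cap a\varpi_3\cdots\varpi_k\,\mathcal U$. Here $a$ is a fixed finite idele generating $x_1x_2$, and $\varpi_i$ is a uniformizer at $x_i$. Fourier inversion on $\mathcal G=K_t^*\backslash\mathbb A_{K_t}^*/\mathcal U$ expresses the first term as
$$\cv(\mathfrak m)\,\kappa_t\int_{\hat{\mathcal G}}\tilde\Phi(\psi)\,\psi(a)\sum_{x_3,\dots,x_k}\ \prod_{i\ge3}\theta(p_i)\psi(x_i)\,d\psi ,$$
where $\tilde\Phi(\psi)=\int\rho(v'/V)\varphi_H(v'-v)\psi_\infty(v')\,dv'$. The measure at infinity is $dv'/Nv'$.

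The function $\tilde\Phi$ decays rapidly in $|\psi_\infty|/Q^2$ and in $|v|/V$, where $|\psi_\infty|$ is the size of the archimedean parameter. The characters whose parameter lies in a given unit ball have Plancherel mass $O(1)$. To see this, apply the same inversion to a twist of the convolution square of a fixed bump function, and use that only $O(1)$ units have bounded conjugates. So the characters with $|\psi_\infty|>B$ are negligible.

The remaining characters have analytic conductor at most $B^A$. By Lemma \ref{good}(a) and (\ref{newton}), those that are not norm characters contribute
$$O\big(B^{C_1}y^{-\epsilon_0(k-2)}\big)=O\big(B^{C_1}V^{-n\epsilon_0/2}\big),$$
with $C_1$ independent of $C_0$ and $k$. We choose $C_0$ so that this is $O(1/B)$.

Now consider a norm character, with Dirichlet character $\omega$. Above a prime $l\nmid W$, the curve $C_t$ has an \'etale point outside $Z$; for $l=p_1,p_2$ we take $x_1,x_2$. So $N(\mathcal U)$ contains the $l$-adic units congruent to $1$ modulo $q$. For $l\mid W$, the $l$-part of $Nz(t)$ divides $W$. So $\mathcal U$ contains the $l$-adic scalars congruent to $1$ modulo $qW^2$. Hence the conductor of $\omega$ divides $4nqW^2$.

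By the class number formula, the norm one subgroup of $\mathcal G$ has volume $\cv(\mathfrak m)\kappa(\mathfrak m)$. On each line of norm characters, $\cv(\mathfrak m)\kappa_t\,d\psi$ is therefore $\mathfrak S_q(v)\,d\xi/2\pi$. The range $|\xi|>Q^3$ is negligible. By Lemma \ref{good}(b) and (\ref{newton}), the line $\omega=1$ gives $\mathfrak S_q(v)M(v)$, and all other terms lie within the stated error. This proves (\ref{small}).

We apply M\"obius inversion to (\ref{small}). The main term of $G^*_{t,q}$ vanishes unless $q$ is squarefree and prime to $W$. For such $q>1$, its squared norm is $\ll\prod_{l\mid q}((1-1/l)^{-n}-1)$, by the Chinese remainder theorem. For $q=1$ its squared norm is $O(1/y)$. Therefore
\begin{equation}\label{maj}
\sum_{q\le Q}\|G^*_{t,q}\|^2/q\ll1/w_0+o(1).
\end{equation}

\emph{Step 2: two fibres.} Put $m=|\det(t,t')|=Wp_1p_2m'$. The pairs with $m<B^2/Q$ have proportion $O_W(1/Q)$, and we discard them. Let $\lambda_t=t_1T_0-t_0T_1$. The shift
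$$d\mapsto d+z_j(\lambda_{t'}e+\lambda_te')$$
preserves all conditions on $d$. It changes $d(t)$ by $\pm mz_j(t)e(t)$ and $d(t')$ by $\pm mz_j(t')e'(t')$.

The map $e\mapsto e(t)$ is onto $O_t$, and its kernel has covering radius $O(B)$. So a change $h\in m'\mathfrak g$ of $d(t)$ is produced by a shift of relative size $O(Q|h|/V+B^2/B')$. The law of $d$ moves by this amount in total variation. Averaging over the two changes with the weights $\varphi_H$ gives
$$\E_d\,F_tF_{t'}=\E_d\,G_{t,m'}G_{t',m'}+o(1)\ll\|G_{t,m'}\|^2+\|G_{t',m'}\|^2+o(1).$$
For fixed $t$, the probability that $q\mid m'$ is $O(1/q)$ for $q\le Q$. For larger $q$, the probability that $q\mid m'\neq0$ is $O_W(1/q)$, since each value of $m$ occurs $O(1)$ times. Now (\ref{goal}) follows from (\ref{pars}) and (\ref{maj}).
\end{proof}

\subsection{The archimedean equation}

In this subsection and the next, $c$ is understood to be zero if $\sigma$ is homologous to zero.

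\begin{lem}\label{arch}
Suppose that arbitrary real functions $\alpha_v,\alpha'_w,\kappa,\kappa'$ satisfy
$$\sum_v\alpha_v(\gamma)\ell_v+\kappa(\gamma)=\sum_w\alpha'_w(\delta)\ell'_w+\kappa'(\delta)+c\,r(\gamma,\delta)$$
on $I\times U$. Then $c=0$, and all the $\alpha_v$ and $\alpha'_w$ are equal to one constant.
\end{lem}

\begin{proof}
Fix $\gamma_0$ and use the variable $\tau$. Put $h=\delta/T_1^b$. Integration by parts and $\bar\sigma=-\sigma$ give
$$\frac{\partial r}{\partial\tau}=-i\int_\sigma\frac{d\log h}{\tau-\pi}.$$
By deforming $\sigma$, this continues along any path in $\C$ that avoids a finite set depending on $\delta$. Consider an end point outside $\pi(\sigma)$. By the residue theorem, the continuation of $r$ there is a primitive of the same integral, plus $\pm2\pi\sum_Pn_P\log h(P(\tau))$. Here $P$ runs through the $n$ branches of $\pi^{-1}$, and $n_P$ is the intersection number of $\sigma$ with the path traced by $P$.

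Near a given $\tau$, choose $n/2+1$ points of $U_0$ at which the vectors $(1,\ell_v)$ are linearly independent. By Cramer's rule, $\alpha_v$ and $\kappa$ are analytic. They continue meromorphically along all paths that avoid a fixed finite set $\Sigma$, which we take to contain $0$ and the branch values.

Choose $\delta\in U_0$ with a zero $Q_w$ such that $\pi(Q_w)\notin\Sigma\cup\pi(\sigma)$. Continue the equation along the image of a general path from $P_v$ to a point near $Q_w$. Then turn once around $\pi(Q_w)$. Comparing the two determinations gives
$$\alpha_v=\alpha'_w(\delta)\pm2\pi c\,n_{P_v}.$$
So $\alpha_v$ is constant near $\tau$. Any loop of $X(\C)$ can be added to the path, so $c=0$. Thus all the $\alpha_v$ equal one constant $\lambda$.

The equation now says that $\kappa-\sum_w(\alpha'_w(\delta)-\lambda)\ell'_w$ is locally constant in $\tau$, for each $\delta\in U$. So $d\kappa/d\tau$ is a rational function vanishing at infinity. For every $\delta\in U_0$, its poles lie under zeros of $\delta$. It is therefore zero. Hence $\alpha'_w=\lambda$ on all of $U$, and $\lambda$ does not depend on $\gamma$.
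\end{proof}

\subsection{Rigidity}

We work along the sequence of measures of Proposition \ref{mix}. A \emph{system} consists of real functions $a(t,x)$ and $a'(d,x)$, vectors $\alpha(t)$ and $\alpha'(d)$ with coordinate sum zero, and a number $c$. All of these may depend on $B$. Put $a_i=a(t,x_i)$, $a'_i=a'(d,x_i)$ and
$$S=\sum_{i=1}^k(a_i-a'_i)+\alpha\cdot\ell-\alpha'\cdot\ell'-c\,r .$$
For a function $\phi$ on $\mathcal P$, put
$$\Delta_\phi=\max\big(|a_1-\phi(x_1)|,\ |a'_1-\phi(x_1)|,\ |\alpha|,\ |\alpha'|,\ |c|\big).$$
Subtracting $\phi$ from both $a$ and $a'$ does not change $S$. Probabilities refer to $\PP_0$ unless stated otherwise.

\begin{lem}\label{l2}
Consider uniformly bounded systems.
\begin{itemize}
\item[(i)] If $a'=\alpha'=c=0$, then $\E_0(a_1^2+|\alpha|^2)\ll\int S^2d\PP+o(1)$. The same holds with the two sides exchanged.
\item[(ii)] If $\int S^2d\PP\to0$, then along a subsequence $\Delta_\phi\to0$ in probability, for suitable $\phi$.
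\end{itemize}
\end{lem}

\begin{proof}
Let $\nu_s$ be the measure on the slice $\{\sum u_i=s\}$ of $[-1,1]^k$ obtained by disintegrating the uniform measure. For $F\in L^2[-1,1]$, let $F^\perp$ be its component orthogonal to the affine functions. We first show that
\begin{equation}\label{slice}
\min_{\kappa\in\R}\int\Big(\sum_iF(u_i)-\kappa\Big)^2d\nu_s\gg\|F^\perp\|^2 .
\end{equation}
The quadratic form on the left is a strictly positive multiplication operator plus a compact operator. It is norm continuous in $s$. If it vanishes at $F$, then $F(u_1)+F(u_2)$ is a function of $u_1+u_2$, so $F$ is affine. This gives (\ref{slice}), uniformly in $s$.

Divide $[-1,1]$ into equal intervals, whose number tends slowly to infinity. Let $\bar a(t,u)$ be the conditional expectation of $a_1$ given $t$ and the interval containing $u_1$. Put $a^\circ=a-\bar a$. Define $\bar a'$ and $a'^\circ$ in the same way. Let $\bar S$ be obtained from $S$ by replacing $a,a'$ with $\bar a,\bar a'$.

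Each term of $S^2$ involves at most two of the $x_i$, and $\PP$ is symmetric in them. We approximate the continuous functions of $(\gamma,\delta,u_1,u_2)$ by sums of products, and apply (IV). By (I), the terms $a_i^\circ-a_i'^\circ$ are asymptotically orthogonal to each other and to $\bar S$. By (III), the variables $t,d,u_1,u_2$ are asymptotically independent. Thus
\begin{equation}\label{var}
\int S^2d\PP=k\,\E_0[\Psi\,(a_1^\circ-a_1'^\circ)^2]+\E_t\E_d\int\bar S^2d\nu_s+o(1),
\end{equation}
where $t$ and $d$ are independent in the last term.

Write $\bar a=\bar a^\perp+\lambda(t)u+\kappa(t)/k$, and likewise for $\bar a'$. By (\ref{slice}) and (\ref{var}), each of the three quantities
$$a_1^\circ-a_1'^\circ,\qquad\|\bar a^\perp-\bar a'^\perp\|,\qquad(\lambda-\lambda')s+\kappa-\kappa'+\alpha\cdot\ell-\alpha'\cdot\ell'-c\,r$$
has mean square $\ll\int S^2d\PP+o(1)$. Statement (i) follows from the linear independence of $1,\ell_v$, and of $1,\ell'_w$.

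In case (ii), the three quantities tend to zero. By (II), $a^\circ$ and $a'^\circ$ are close to one function of $x$. By independence, $\bar a^\perp$ and $\bar a'^\perp$ are close to one function of $u$.

Pass to a subsequence along which $c$ converges, and along which $(\gamma,\alpha,\lambda,\kappa)$ and $(\delta,\alpha',\lambda',\kappa')$ converge in law. The supports of the two limit laws surject onto $I$ and $U$. The third quantity vanishes on their product. Apply Lemma \ref{arch} to arbitrary sections of these two surjections. In the limit, $c=0$ and $\alpha_v+\lambda=\alpha'_w+\lambda'$ is constant. Hence $\alpha=\alpha'=0$, and $\lambda=\lambda'$ and $\kappa=\kappa'$ are constants. This proves (ii).
\end{proof}

The systems that come from (\ref{rec}) satisfy no a priori bound. The next lemma supplies one.

\begin{lem}\label{bdd}
Let $\eta>0$ be small enough. Suppose that $S=0$ on the support of $\PP$, and that $\PP_0(\Delta_0>1)\le\eta$. Then, for suitable $\phi$, we have $\Delta_\phi=O_\eta(1)$ with probability $1-o(1)$.
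\end{lem}

\begin{proof}
Put $\epsilon=\sqrt\eta$ and $K=1/\epsilon$. Implied constants do not depend on $\eta$. By (IV), the measures $\PP$ and $\PP_0$ are comparable up to $o(1)$ on the product events used below.

Let $\lambda(t)$ be the least number $\lambda\ge|\alpha(t)|$ with $\PP_0(|a_1|>\lambda\mid t)\le\epsilon$. Let $e$ be the probability of $E=\{\lambda>K\}$. We show that $e=o(1)$.

On $E$, let $\tilde\alpha=\alpha/\lambda$, and let $\tilde a$ be $a/\lambda$ truncated to $[-1,1]$. Set both to zero outside $E$. On $E$, the equation $S=0$ gives $\sum\tilde a_i+\tilde\alpha\cdot\ell=O(\epsilon)$, unless some $|a_i|>\lambda$, some $|a'_i|>1$, or $|\alpha'|>1$. By (III), these exceptions have $\PP$-measure $O(\epsilon e)+o(1)$. Lemma \ref{l2}(i) gives
$$\E_0(\tilde a_1^2+|\tilde\alpha|^2)\ll\epsilon e+o(1).$$
So $\E_0(\tilde a_1^2+|\tilde\alpha|^2\mid t)\ll\epsilon$ on a set $E'\subset E$ of probability at least $e/2-o(1)$.

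On $E'$ we have $|\alpha|<\lambda$. By the minimality of $\lambda$, the event $F=\{t\in E',\ |a_1|\ge\lambda\}$ has probability at least $\epsilon\PP_0(E')$. On $F$, the equation $S=0$ forces $|\tilde a_i|>1/2k$ for some $i\ge2$, or some $|a'_i|>1$, or $|\alpha'|>1$. By (I) and (III),
$$\PP_0(F)\ll\epsilon\PP_0(F)+\epsilon^2e+o(1).$$
Hence $\epsilon e\ll\epsilon^2e+o(1)$, and so $e=o(1)$. The same argument applies on the side of $d$.

Let $\phi(x)$ be a median of $a'_1$ given $x_1=x$. Let $K'$ be a large multiple of $K$, and put $F'=\{a_1>\phi(x_1)+K'\}$. By (II), the event $F'\cap\{a'_1\le\phi(x_1)\}$ has probability at least $\PP_0(F')/2-o(1)$. On this event, outside a set of measure $o(1)$, the equation forces $|a_i|>K$ or $|a'_i|>K$ for some $i\ge2$. By (I) and (III), $\PP_0(F')\ll\epsilon\PP_0(F')+o(1)$. So $\PP_0(F')=o(1)$.

Treating the opposite sign in the same way gives $|a_1-\phi|\le K'$ with probability $1-o(1)$. The same argument then applies to the event $\{|a'_1-\phi|>2K'\}$.
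\end{proof}

\begin{prop}\label{rigid}
If $S=0$ on the support of $\PP$, then $c=0$ for large $B$, and $\PP_0(\alpha'\ne0)\to0$.
\end{prop}

\begin{proof}
Otherwise there are a small $\eta$ and a subsequence along which $c\ne0$ or $\PP_0(\alpha'\ne0)>\eta$. The probability spaces are finite, so
$$\inf\{\varrho:\ \PP_0(\Delta_\phi>\varrho)\le\eta\text{ for some }\phi\}$$
is positive and finite. Rescale each system so that this infimum is $1/2$.

By Lemma \ref{bdd}, after subtracting a function $\phi$ the system is bounded with probability $1-o(1)$. Replace the exceptional values by zero. Then $\int S^2d\PP\to0$. By Lemma \ref{l2}(ii), the infimum tends to zero along a subsequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $(t,d,x_1,\dots,x_k)$ lie in the support of $\PP$. Apply (\ref{rec}) to $\{f,h\}$, where $f=t_1-t_0\pi$ and $h=d/T_1^b$. Since $t$ is primitive and $d(t)O_t=x_1\cdots x_k$, both functions are units along all vertical curves. The fibres of $\pi$ over $0$ and $\infty$ contribute a function of $t$ and a function of $d$. So does the difference between $r_\sigma\{f,h\}$ and $r(\gamma,\delta)$. We get
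$$\chi_{C_t}(d(t))-\chi_D(f)=c\,r(\gamma,\delta)+\kappa(t)+\kappa'(d),$$
where $\chi_D$ is the sum over the components of $D$.

Expand both terms on the left by (\ref{dir}). The scheme $C_t\cap D$ is the reduced union of the $x_i$. So both curves are regular at these points, and each cuts out a uniformizer on the other. The valuations of $T_0$ on $D$ depend only on $d$. We absorb the functions of $t$ alone into $a$, and those of $d$ alone into $a'$. The equation becomes $S=0$, with $\alpha'(d)$ the archimedean coefficients of $\chi_D$.

By Proposition \ref{rigid}, $c=0$. Moreover there are $d\in d_1+z\Lambda_1$ and $d^*\in d_2+z\Lambda_2$ such that $\chi_D$ and $\chi_{D^*}$ kill units. The curves $D$ and $D^*$ are disjoint from $Z$, so $z'/z''$ is a unit on them. Apply (\ref{rec}) to $\{z'/z'',\,d/d^*\}$. The only surviving term is a nonzero multiple of $\chi_{P_0}(\varepsilon)$. Hence $\chi_{P_0}(\varepsilon)=0$.
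\end{proof}

\begin{thebibliography}{DJZ}
\bibitem[Be]{Be} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Bl]{Bl} S. Bloch, \emph{Algebraic $K$-theory and classfield theory for arithmetic surfaces}, Ann. of Math. 114 (1981).
\bibitem[BG]{BG} S. Bloch, D. Grayson, \emph{$K_2$ and $L$-functions of elliptic curves: computer calculations}, Contemp. Math. 55 (1986).
\bibitem[DJZ]{DJZ} T. Dokchitser, R. de Jeu, D. Zagier, \emph{Numerical verification of Beilinson's conjecture for $K_2$ of hyperelliptic curves}, Compos. Math. 142 (2006).
\bibitem[DK]{DK} W. Duke, E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[GLL]{GLL} O. Gabber, Q. Liu, D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015).
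\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[Ka]{Ka} K. Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, Contemp. Math. 55 (1986).
\bibitem[KS]{KS} K. Kato, S. Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. 55 (1986).
\bibitem[KeS]{KeS} M. Kerz, S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. IH\'ES 115 (2012).
\bibitem[LJ]{LJ} H. Liu, R. de Jeu, \emph{On $K_2$ of certain families of curves}, arXiv:1402.4822.
\bibitem[Pi]{Pi} A. Pirutka, \emph{Invariants birationnels dans la suite spectrale de Bloch-Ogus}, arXiv:1106.3001.
\bibitem[Po]{Po} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).
\bibitem[Ra]{Ra} W. Raskind, \emph{On $K_1$ of curves over global fields}, Math. Ann. 288 (1990).
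\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\bibitem[SS]{SS} A. Skorobogatov, E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. 231 (2023).
\end{thebibliography}

\end{document}
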